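# When Is a Randomized Experiment Gaussian? Sharp Asymptotic Equivalence for Distributional Treatment Effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaussian limits for regression-adjusted distributional treatment effects have been derived one estimator at a time. We determine when the whole trial is Gaussian. Suppose the conditional outcome densities are bounded away from zero and have smoothness $s$ in $D$ continuous variables. If $s>D/2$, the trial is asymptotically equivalent, in Le Cam's sense, to a Gaussian regression with known variance. The distance is at most $n^{-(2s-D)/(4s+2D)}$ up to logarithms. For binary outcomes, both the threshold and the exponent are sharp. The result covers discrete, continuous and mixed outcomes, covariate-adaptive and multi-stage designs, and density estimation in every dimension. For distributional regression with $p$ regressors, the boundary is $p\asymp\sqrt n$ up to logarithms. These conclusions follow from a general criterion based on Kolmogorov widths, and we show that entropy conditions cannot replace it.

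*Keywords:* Randomized experiment, Distributional treatment effect, Distributional regression, Asymptotic equivalence, Le Cam distance, Martingale embedding

*JEL Codes:* C14, C21, C44, C90

## 1 Introduction

Randomized controlled trials identify the outcome distribution under each treatment and for each value of the pre-treatment covariates. Everything a trial reveals about treatment heterogeneity is a feature of these conditional distributions. Oka, Yasui, Hayakawa and Byambadalai (2024) fit them by distributional regression and average the fit to estimate the distributional treatment effect (DTE). They derive a Gaussian limit for this estimator and show that it is efficient under correct specification.

Researchers usually want to know more than the DTE. They ask for whom the distribution moves, how many people may be harmed, and whom to treat. These questions concern conditional effects or non-smooth functionals, often with rates slower than $\sqrt n$. A functional central limit theorem for one estimator does not say what is possible in such problems. In Gaussian regression they are much easier to study. It is therefore natural to ask when a trial can be replaced by a Gaussian regression for all purposes at once.

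In this paper, we answer that question. We replace each outcome by a noisy Gaussian observation of the square root of its conditional density. We then bound the Le Cam distance between the two experiments over the whole parameter space. When this distance is small, every estimator, confidence band, test or treatment rule in one experiment has a counterpart in the other with nearly the same distribution.

Our general theorem has two requirements, up to logarithms. The conditional densities must be estimable uniformly at a rate faster than $n^{-1/4}$. They must also be approximable by $m$-dimensional linear spaces at a rate faster than $m^{-1/2}$. For Hölder classes this gives equivalence whenever $s>D/2$. For distributional regression it gives equivalence with almost $\sqrt n$ regressors. We prove matching lower bounds for binary outcomes.

The paper contributes to three lines of research. First, it adds to the optimality theory of experiments. Hahn (1998) and Armstrong (2022) obtain efficiency bounds for smooth parameters. Hirano and Porter (2009, 2023) obtain Gaussian limit experiments for treatment choice and for batched designs. These approximations are local: they hold in $n^{-1/2}$-neighborhoods of a fixed distribution. Ours is global and nonparametric.

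Second, it adds to the theory of asymptotic equivalence begun by Brown and Low (1996) and Nussbaum (1996). For non-Gaussian data in one variable, equivalence for $s>1/2$ was proved by Nussbaum (1996) for densities and by Grama and Nussbaum (1998) for generalized linear models. Brown, Carter, Low and Zhang (2004) give a constructive proof. Brown and Zhang (1998) show that the threshold is sharp, and Ray and Schmidt-Hieber (2018) find the rate for $s\le1$. The dyadic constructions in this work rest on piecewise constant approximation, which does not exploit smoothness above one. Yet $s>D/2$ forces $s>1$ as soon as $D\ge2$. Reiß (2008) reaches this threshold in several variables for regression errors that are already Gaussian. Carter (2002) treats multinomial experiments of growing dimension. As far as we know, Theorem 2 is the first result to reach the threshold $D/2$ for non-Gaussian data in every dimension.

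Third, our method builds on the martingale embeddings of Eldan (2016) and Eldan, Mikulincer and Zhai (2020). From them we take the idea of generating each observation by a projected Brownian motion and replacing the summed quadratic variation by its mean. Their results, like strong approximations of empirical processes (Cattaneo and Yu, 2024), couple under one fixed distribution. Equivalence requires one construction that works under all parameter values, including nearly singular ones. We obtain it from Girsanov's theorem, using the fact that the embedded observations remain independent under every parameter value.

Section 2 defines the two experiments. Section 3 states the results, and Section 4 concludes. All proofs are in the Supplementary Material.

## 2 Treatment Effects and Statistical Experiments

We write $\|\cdot\|$ for the Euclidean or operator norm and $\|\cdot\|_\infty$ for the supremum norm. All sample spaces are standard Borel, and $n\ge3$. Constants $c,C>0$ depend only on the fixed constants in the assumptions in force.

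### 2.1 Setup and Treatment Effects

Unit $i=1,\dots,n$ has covariates $x_i\in\mathcal X$ and receives treatment $w_i\in\mathcal K=\{1,\dots,K\}$. We call $(w_i,x_i)_{i\le n}$ the design and condition on it until Section 3.4. Given the design, the outcomes $Y_i\in\mathcal Y$ are independent. The outcome $Y_i$ has density $f(w_i,x_i,\cdot)$ with respect to a known probability measure $\nu$. This holds whenever units are sampled independently and assignment uses only the covariates and a randomization device.

The unknown $f$ belongs to a class $\mathcal F$. For a real outcome, the conditional DTE is
$$
\Delta_{k,k'}(y\mid x)=\int_{y'\le y}\{f(k,x,y')-f(k',x,y')\}\,\nu(dy').
$$
The DTE is its average over the covariates. Probability and quantile treatment effects are also functionals of $f$ and the covariate distribution. So are optimal treatment rules and the covariate-assisted bounds on the distribution of individual effects (Fan and Park, 2010).

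Put $\mathcal Z=\mathcal K\times\mathcal X\times\mathcal Y$, and let $\mu_i$ be the product of the point mass at $(w_i,x_i)$ with $\nu$. The trial is the experiment
$$
\mathcal E_n:\qquad O_i=(w_i,x_i,Y_i)\sim f\,d\mu_i\quad\text{independently},\qquad f\in\mathcal F .
$$
Theorem 1 uses only that the $\mu_i$ are known probability measures on some space $\mathcal Z$.

### 2.2 The Gaussian Experiment

Let $\mathbb W_i$ be independent Gaussian white noises on $L^2(\mu_i)$. In the Gaussian experiment we observe
$$
\mathcal G_n:\qquad Z_i(u)=2\int u\sqrt f\,d\mu_i+\mathbb W_i(u),\qquad u\in L^2(\mu_i),\quad i\le n .
$$
If the outcome takes finitely many values $j$, this is the regression
$$
Z_{ij}=2\sqrt{\Pr(Y_i=j)}+\varepsilon_{ij},\qquad \varepsilon_{ij}\ \text{i.i.d. }N(0,1). \tag{1}
$$
With one arm, no covariates and $\mathcal Y=[0,1]^D$, the experiment $\mathcal E_n$ is density estimation. By sufficiency, $\mathcal G_n$ then reduces to $dZ=2\sqrt f\,dy+n^{-1/2}d\mathbb W$.

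### 2.3 Le Cam Distance

For experiments $\mathcal E=(P_f)$ and $\mathcal G=(Q_f)$, the Le Cam distance is
$$
\mathrm{LC}(\mathcal E,\mathcal G)=\max\Big\{\inf_{\mathsf K}\sup_f \mathrm{TV}(\mathsf KP_f,Q_f),\ \inf_{\mathsf K}\sup_f \mathrm{TV}(P_f,\mathsf KQ_f)\Big\}.
$$
The infima are over Markov kernels that do not depend on $f$. We use the following standard facts (Le Cam and Yang, 2000).

- LC satisfies the triangle inequality.
- Passing to a sufficient statistic gives an experiment at distance zero.
- On a common sample space, $\mathrm{LC}\le\sup_f\mathrm{TV}(P_f,Q_f)$.
- For two Gaussian shifts, TV is at most half the distance between their means.

## 3 Theoretical Results

We first give a general bound. We then apply it to smooth conditional distributions and to distributional regression, and we state its consequences for inference.

### 3.1 A General Equivalence Theorem

For $g\in\mathcal F$, let $\mathcal F(g,\delta)=\{f\in\mathcal F:\|f-g\|_\infty\le\delta\}$. Define the local Kolmogorov widths and their weighted sum by
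$$
\omega_m(\delta)=\sup_{g\in\mathcal F}\ \inf_{\dim V\le m}\ \sup_{f\in\mathcal F(g,\delta)}\ \inf_{v\in V}\|f-g-v\|_\infty,
\qquad
\rho_n(\delta)=\sum_{m=1}^n\frac{\omega_{m-1}(\delta)}{\sqrt m}.
$$
Here $V$ ranges over linear spaces of bounded measurable functions. Note that $\omega_m(\delta)\le\delta$.

**Assumption 1.**

(a) Every $f\in\mathcal F$ satisfies $1/L\le f\le L$ and $\int f\,d\mu_i=1$ for all $i$.

(b) There are a partition $I_1,I_2$ of the units, an estimator $\tilde f_1$ based on $(O_i)_{i\in I_1}$, and an estimator $\tilde f_2$ based on $(Z_i)_{i\in I_2}$. Both take values in a countable subset of $\mathcal F$, and $\sup_f\Pr_f(\|\tilde f_j-f\|_\infty>\delta)\le\gamma$ for $j=1,2$.

**Theorem 1.** *Under Assumption 1, with $C$ depending only on $L$,*
$$
\mathrm{LC}(\mathcal E_n,\mathcal G_n)\le C\big\{(\log n)^{3/2}\rho_n(\delta)+(\log n)\sqrt n\,\delta^2\big\}+2\gamma .
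$$

The term $\sqrt n\,\delta^2$ is the familiar $n^{-1/4}$ requirement of semiparametric theory. The term $\rho_n(\delta)$ tends to zero with $\delta$ when the widths decay like $m^{-a}$ for some $a>1/2$. The sample space needs no geometric structure.

Functional central limit theorems are usually proved under entropy conditions. The next result shows that no such condition can take the place of $\rho_n$.

**Proposition 1.** *For $n$ a power of two, there is a class of $2n$ binary-outcome models, with all success probabilities within $O(n^{-1/2})$ of $1/2$, such that $\liminf_n\mathrm{LC}(\mathcal E_n,\mathcal G_n)>0$.*

This class has entropy at most $\log(2n)$, and it satisfies Assumption 1 with $\gamma=0$ and $\delta=O(n^{-1/2})$.

### 3.2 Smooth Conditional Distributions

The $C^s$ norm of a function is the maximum of two kinds of quantities: the supremum norms of its derivatives of order less than $s$, and the Hölder constants, with exponent $s-\lceil s\rceil+1$, of its derivatives of order $\lceil s\rceil-1$.

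**Assumption 2.**

(a) $\mathcal X=[0,1]^d$ with $d\ge0$. The space $\mathcal Y$ consists of finitely many atoms and at most one cube $[0,1]^e$, with $e=0$ if there is no cube. The measure $\nu$ gives equal mass to these pieces and is uniform on the cube. Thus $\mathcal Z$ is a finite disjoint union of cubes of dimension at most $D=d+e\ge1$. The class $\mathcal F$ consists of all conditional densities $f\ge1/L$ with $C^s$ norm at most $L$ on each of these cubes.

(b) For every integer $q\ge1$ with $q^d\le\sqrt n$, each cell of the regular partition of $\mathcal X$ into $q^d$ cubes contains between $n/(Lq^d)$ and $Ln/q^d$ units from each arm.

Part (b) is mild. Suppose the covariates are i.i.d. with a density bounded away from zero and infinity, the assignment probabilities are fixed, and $L$ is large. Chernoff bounds then show that (b) fails with probability at most $Ce^{-c\sqrt n}$ under simple randomization, complete randomization, or independently randomized blocks of bounded size, such as matched pairs.

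Define
$$
r_n=n^{-(2s-D)/(4s+2D)} .
$$

**Theorem 2.** *Suppose that Assumption 2 holds.*

*(a) If $s>D/2$, then $\mathrm{LC}(\mathcal E_n,\mathcal G_n)\le C\,r_n(\log n)^2$.*

*(b) Suppose the outcome is binary, so that $D=d$, and $L\ge3$. For all large $n$,*
$$
\mathrm{LC}(\mathcal E_n,\mathcal G_n)\ge
\begin{cases}
c\,r_n/\sqrt{\log n}, & s>D/2,\\
c, & s\le D/2 .
\end{cases}
$$

For binary outcomes, equivalence therefore holds if and only if $s>D/2$, and the distance is then $r_n$ up to logarithms. With $K=1$ and $d=0$, part (a) extends the theorem of Nussbaum (1996) to densities on $[0,1]^D$ for all $s>D/2$.

### 3.3 Distributional Regression

We now consider the model of Oka et al. (2024) with a growing number of regressors.

**Assumption 3.**

(a) $\mathcal Y=\{1,\dots,J\}$, $\nu$ is uniform, and
$$
\Pr(Y_i\le j)=\Lambda\big(T(x_i)^\top\beta_{w_i}(j)\big),\qquad j<J .
$$
Here $T(x)\in\mathbb R^p$, and $\Lambda$ is the identity or the logistic function. The class $\mathcal F$ consists of all such models with $\Pr(Y_i=j)\ge1/L$ for all $i$ and $j$.

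(b) $\|T(x_i)\|^2\le Lp$ for all $i$. The units can be split into two sets such that, within each set and arm, $n^{-1}\sum_i T(x_i)T(x_i)^\top$ has eigenvalues in $[1/L,L]$.

**Theorem 3.** *Suppose that Assumption 3 holds. The constants below do not depend on $p$.*

*(a) $\mathrm{LC}(\mathcal E_n,\mathcal G_n)\le C\,p\,(\log n)^{5/2}/\sqrt n$.*

*(b) Let $J=2$ and $L\ge5$. Let $T$ be $\sqrt p$ times the vector of indicators of $p$ strata, with equally many units in each stratum and arm. If $p\le cn$, then $\mathrm{LC}(\mathcal E_n,\mathcal G_n)\ge c\,r/\sqrt{\log(e/r)}$, where $r=\min(1,p/\sqrt n)$.*

### 3.4 Inference and Design

Consider a trial run in $B\ge1$ stages of sizes $n_1,\dots,n_B\ge3$. The covariates may be random, and their distribution may be an additional unknown parameter. At each stage, assignments may depend on the covariates, on observations from earlier stages, and on a randomization device. A *procedure* consists of such an assignment strategy and a final decision rule.

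**Corollary 1.** *Let Assumption 2(a) hold with $s>D/2$. Take a procedure for the real outcomes under which, for every parameter value, all stages satisfy Assumption 2(b) with probability at least $1-\gamma$. Then there is a procedure for the Gaussian observations such that the two joint laws of covariates, assignments and decision differ in total variation by at most*
$$
\gamma+C\sum_{b=1}^B r_{n_b}(\log n_b)^2
$$
*for every parameter value. The same holds with the roles of the two experiments reversed.*

The decision may be an estimate of the conditional DTE, a confidence band, a test of no effect, or a treatment rule. No differentiability of the target is needed. Coverage, power, the distribution of a band's width, and the risk under any loss in $[0,1]$ all carry over with the stated error. This applies to impossibility results as well as to constructions.

## 4 Conclusion

We have shown when a randomized trial with covariates can be replaced by a Gaussian regression for every decision problem with bounded loss. The boundary is $s=D/2$ for smooth conditional distributions and $p\asymp\sqrt n$, up to logarithms, for distributional regression.

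Several limits remain. The upper and lower bounds differ by logarithmic factors, and the lower bounds are proved only for binary outcomes. We require densities bounded away from zero. The Markov kernels in the proof are theoretical devices, and we do not claim that they can be computed efficiently.

# Supplementary Material

## A Theoretical Results

### A.1 Local Gaussian Approximation

The following lemma is the main step. Its bound does not depend on the dimension $m$.

**Lemma A.1.** *Let $(P_i)_{i\in I}$, with $|I|\le n$, be probability measures on $\mathcal Z$. Let $\phi:\mathcal Z\to\mathbb R^m$ be measurable, with finite range and $\|\phi\|\le1$. Put*
$$
\xi_i=\phi-\int\phi\,dP_i,\qquad \Sigma=\sum_i\int\xi_i\xi_i^\top dP_i .
$$
*Suppose every $\theta\in\Theta\subset\mathbb R^m$ satisfies $\|\theta\|\le b$ and $\|\theta^\top\xi_i\|_\infty\le\eta\le1/2$ for all $i$. Then the experiments*
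$$
\Big(\bigotimes_i(1+\theta^\top\xi_i)P_i\Big)_{\theta\in\Theta}
\qquad\text{and}\qquad
\big(N(\Sigma\theta,\Sigma)\big)_{\theta\in\Theta}
$$
*are at Le Cam distance at most $C\{b(\log n)^{3/2}+\sqrt n\,\eta^2\log n\}$, where $C$ is absolute.*

**Proof.** We realize both experiments on one Wiener space and compare their drifts.

*Step 1: embedding.* Append a distinct standard basis vector to each value of $\phi$, and append zeros to $\theta$. The likelihood ratios of both experiments are unchanged. We may therefore assume that the values of $\phi$ are the vertices of a simplex and have norm at most $\sqrt2$.

For a point $x$ of the simplex, let $\Gamma(x)$ be the orthogonal projection onto the linear space parallel to the smallest face containing $x$. Under a measure $\mathbb P_0$, let $B^0$ and $B^i$, $i\in I$, be independent standard Brownian motions. Define
$$
M_0^i=\int\phi\,dP_i,\qquad dM_t^i=\Gamma_t^i\,dB_t^i,\qquad \Gamma_t^i=\Gamma(M_t^i).
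$$
This process is constructed in finitely many stages. At each stage we run the projected Brownian motion until it reaches the relative boundary of the current face. The process stops at a vertex at a finite time $\tau_i$. Barycentric coordinates are affine functions, so those of $M^i$ are bounded martingales. Hence $M_\infty^i$ has the law of $\phi$ under $P_i$.

The process $\|M_t^i\|^2-\int_0^t\operatorname{rank}\Gamma_s^i\,ds$ is a martingale, and the rank is at least one before $\tau_i$. The conditional expected remaining time to absorption is therefore always at most $2$. Markov's inequality, applied on successive intervals of length $4$, gives
$$
\mathbb P_0(\tau_i>t)\le2^{1-t/4}. \tag{A.1}
$$
Put $A_t=\sum_i\Gamma_t^i$ and $\bar A_t=\mathbb E_0A_t$. By the Itô isometry,
$$
\int_0^\infty\bar A_t\,dt=\Sigma,\qquad \theta^\top\Sigma\theta\le n\eta^2. \tag{A.2}
$$

*Step 2: two families of measures.* Let $h_t^i=\theta^\top(M_t^i-M_0^i)$, so that $|h_t^i|\le\eta$. Define
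$$
d\mathbb P_\theta=\prod_i(1+h_\infty^i)\,d\mathbb P_0 .
$$
The endpoints $(M_\infty^i)_i$ are sufficient. Their law is that of the sufficient statistic $(\phi(O_i))_i$ in the first experiment. So $(\mathbb P_\theta)$ is equivalent to that experiment. Since the density is a product, the paths $M^i$ remain independent under $\mathbb P_\theta$.

Stack $B^0$ and the $B^i$ into a vector $\mathbf B$. Stack the identity matrix $\mathrm{Id}$ and the $\Gamma_t^i$ into a matrix $R_t$, so that $R_t^\top R_t=A_t+\mathrm{Id}$. By Lévy's characterization,
$$
\tilde B_t=\int_0^t(A_s+\mathrm{Id})^{-1/2}R_s^\top\,d\mathbf B_s
$$
is a $\mathbb P_0$-Brownian motion. Since $\bar A_t$ is deterministic, $S=\int_0^\infty\bar A_t^{1/2}d\tilde B_t$ has law $N(0,\Sigma)$. Define
$$
d\mathbb Q_\theta=\exp\big(\theta^\top S-\tfrac12\theta^\top\Sigma\theta\big)\,d\mathbb P_0 .
$$
Here $S$ is sufficient and has law $N(\Sigma\theta,\Sigma)$. So $(\mathbb Q_\theta)$ is equivalent to the second experiment.

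The two densities are the stochastic exponentials of $\int\mathbf u_t^\top d\mathbf B_t$ and $\int\mathbf v_t^\top d\mathbf B_t$, where
$$
\mathbf u_t=\Big(0,\ \Big(\frac{\Gamma_t^i\theta}{1+h_t^i}\Big)_{i\in I}\Big),\qquad
\mathbf v_t=R_t(A_t+\mathrm{Id})^{-1/2}\bar A_t^{1/2}\theta .
$$
Girsanov's theorem gives
$$
\mathrm{KL}(\mathbb P_\theta\,\|\,\mathbb Q_\theta)=\frac12\int_0^\infty\mathbb E_\theta\|\mathbf u_t-\mathbf v_t\|^2\,dt, \tag{A.3}
$$
provided the right side is finite. We now bound it.

*Step 3: the drifts at a fixed time.* We drop the index $t$. Since $\mathbb E_\theta\Gamma^i=\mathbb E_0[(1+h^i)\Gamma^i]$,
$$
(1-\eta)\bar A\preceq\mathbb E_\theta A\preceq(1+\eta)\bar A. \tag{A.4}
$$
Directly from the definition of $\mathbf u$,
$$
\|\mathbf u-R\theta\|^2\le b^2+4\eta^2\,\theta^\top A\theta. \tag{A.5}
$$
Put
$$
U=(A+\mathrm{Id})^{1/2},\qquad V=(\mathbb E_\theta A+\mathrm{Id})^{1/2},\qquad V_0=(\bar A+\mathrm{Id})^{1/2}.
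$$
The map $RU^{-1}$ is an isometry, and $\|V_0-\bar A^{1/2}\|\le1$. Therefore
$$
\|R\theta-\mathbf v\|=\|(U-\bar A^{1/2})\theta\|\le\|(U-V)\theta\|+\|(V-V_0)\theta\|+b. \tag{A.6}
$$

For any positive definite $X,X'$, differentiating $e^{-sX}(X-X')e^{-sX'}$ in $s$ gives
$$
X-X'=\int_0^\infty e^{-sX}(X^2-X'^2)e^{-sX'}\,ds. \tag{A.7}
$$
Each $X\in\{U,V,V_0\}$ has spectrum in $[1,\sqrt{n+1}]$. Hence $\|e^{-sX}\|\le e^{-s}$ and
$$
\int_0^\infty e^{-s}\|Xe^{-sX}\|\,ds\le\int_0^\infty e^{-s}\min\big(\sqrt{n+1},\,s^{-1}\big)\,ds\le C\log n. \tag{A.8}
$$

Under $\mathbb P_\theta$, the matrix $U^2-V^2=\sum_i(\Gamma^i-\mathbb E_\theta\Gamma^i)$ is a sum of independent centered terms. For every deterministic vector $y$, it follows that
$$
\mathbb E_\theta\|(U^2-V^2)y\|^2\le\sum_i\mathbb E_\theta\|\Gamma^iy\|^2=y^\top(\mathbb E_\theta A)y\le\|Vy\|^2 .
$$
Apply this with $y=e^{-sV}\theta$. By (A.7), Minkowski's inequality and (A.8),
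$$
\big(\mathbb E_\theta\|(U-V)\theta\|^2\big)^{1/2}\le\int_0^\infty e^{-s}\|Ve^{-sV}\theta\|\,ds\le Cb\log n. \tag{A.9}
$$

Next, (A.4) gives $\|V_0^{-1}(V^2-V_0^2)V_0^{-1}\|\le\eta$ and $\|V^{-1}V_0\|\le\sqrt2$. By (A.7),
$$
(V-V_0)\theta=\int_0^\infty\big(Ve^{-sV}\big)\big(V^{-1}V_0\big)\big(V_0^{-1}(V^2-V_0^2)V_0^{-1}\big)\,e^{-sV_0}V_0\theta\,ds .
$$
With (A.8), this yields
$$
\|(V-V_0)\theta\|\le C\eta(\log n)\,\|V_0\theta\|\le C\eta(\log n)\,(\theta^\top\bar A\theta+b^2)^{1/2}. \tag{A.10}
$$
Combining (A.4)–(A.6), (A.9) and (A.10), we obtain
$$
\mathbb E_\theta\|\mathbf u_t-\mathbf v_t\|^2\le C(\log n)^2\big(b^2+\eta^2\,\theta^\top\bar A_t\theta\big). \tag{A.11}
$$

*Step 4: integration.* We use (A.11) for $t\le t_0=4\log_2n$. For $t>t_0$, we use $\|\mathbf u_t\|^2\le4\theta^\top A_t\theta$ and $\|\mathbf v_t\|^2=\theta^\top\bar A_t\theta$. With (A.4) and (A.1), these give
$$
\mathbb E_\theta\|\mathbf u_t-\mathbf v_t\|^2\le14\,\theta^\top\bar A_t\theta\le14\,b^2n\,2^{1-t/4}.
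$$
The integral of this bound over $t>t_0$ is at most $Cb^2$. By (A.2) and (A.3),
$$
\mathrm{KL}(\mathbb P_\theta\,\|\,\mathbb Q_\theta)\le C\big\{b^2(\log n)^3+n\eta^4(\log n)^2\big\}.
$$
Pinsker's inequality completes the proof. ∎

### A.2 Proof of Theorem 1

The division into a local and a global step follows Nussbaum (1996). Write
$$
\rho=\rho_n(\delta),\qquad \epsilon_n=(\log n)^{3/2}\rho+(\log n)\sqrt n\,\delta^2 .
$$
We may assume that $\delta$ is below a small constant depending on $L$, since otherwise the claimed bound exceeds one. Fix $g\in\mathcal F$ and a set $I$ of units.

*Step 1: factorization.* Let $\bar l=\lfloor\log_2n\rfloor$. For $0\le l\le\bar l$, put $a_l=\omega_{2^l-1}(\delta)+\epsilon$, where $\epsilon>0$ will tend to zero. Choose spaces $V_l$ of dimension at most $2^l-1$ such that each $f\in\mathcal F(g,\delta)$ has an approximant $v_l\in V_l$ with $\|f-g-v_l\|_\infty\le a_l$. In particular, $v_0=0$.

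The increment $v_l-v_{l-1}$ lies in $V_l+V_{l-1}$, which has dimension at most $2^{l+1}$. Its supremum norm is at most $2a_{l-1}$.

John's (1948) theorem states that an $m$-dimensional normed space carries a Euclidean norm $|\cdot|$ that lies between the given norm and $\sqrt m$ times it. Apply this to $V_l+V_{l-1}$ with the supremum norm. Evaluation at $z$ is then represented by a vector $\phi_l(z)$ with $|\phi_l(z)|\le1$, and
$$
|v_l-v_{l-1}|\le b_l:=4\cdot2^{(l-1)/2}a_{l-1}.
$$
Let $b_*=\sum_{l=1}^{\bar l}b_l$, and define
$$
\phi=\frac1{Lg}\bigoplus_{l=1}^{\bar l}\sqrt{b_l/b_*}\;\phi_l,\qquad
\theta_f=L\bigoplus_{l=1}^{\bar l}\sqrt{b_*/b_l}\;(v_l-v_{l-1}).
$$
Then $\|\phi\|\le1$, $\|\theta_f\|\le Lb_*$ and $\theta_f^\top\phi=v_{\bar l}/g$.

Round $\phi$ to a sufficiently fine finite subset of the unit ball. With $h=(f-g)/g$, we then have $\|h-\theta_f^\top\phi\|_\infty\le2La_{\bar l}$. Since the widths are nonincreasing, grouping the sum that defines $\rho$ into dyadic blocks gives
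$$
b_*+\sqrt n\,a_{\bar l}\le C(\rho+\sqrt n\,\epsilon). \tag{A.12}
$$

*Step 2: local equivalence.* Let $P_i=g\,\mu_i$, and define $\xi_i$ and $\Sigma$ as in Lemma A.1. Because $\int h\,dP_i=0$,
$$
\|h-\theta_f^\top\xi_i\|_\infty\le4La_{\bar l},\qquad \|\theta_f^\top\xi_i\|_\infty\le C(\delta+\epsilon)\le\tfrac12 .
$$
The squared Hellinger distance between $f\mu_i=(1+h)P_i$ and $(1+\theta_f^\top\xi_i)P_i$ is at most $Ca_{\bar l}^2$. The two product measures therefore differ by at most $C\sqrt n\,a_{\bar l}$ in total variation.

In the Gaussian experiment, subtract the known function $2\sqrt g$. Uniformly on $\mathcal Z$, the mean for unit $i$ becomes
$$
2\sqrt f-2\sqrt g=\sqrt g\;\theta_f^\top\xi_i+O(\delta^2+a_{\bar l}).
$$
Dropping the remainder costs at most $C\sqrt n(\delta^2+a_{\bar l})$ in total variation. In the resulting experiment, $\sum_iZ_i(\sqrt g\,\xi_i)$ is sufficient and has law $N(\Sigma\theta_f,\Sigma)$.

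Apply Lemma A.1 and (A.12), and let $\epsilon\to0$. Restricted to $\mathcal F(g,\delta)$, the experiments $(O_i)_{i\in I}$ and $(Z_i)_{i\in I}$ are at distance at most $C\epsilon_n$.

*Step 3: globalization.* Consider the hybrid experiment that observes $(O_i)_{i\in I_1}$ and $(Z_i)_{i\in I_2}$. To pass between $\mathcal E_n$ and the hybrid, in either direction, compute $g=\tilde f_1$ and apply the corresponding kernel from Step 2 to the data in $I_2$. These data are independent of $\tilde f_1$. The construction is measurable because $\tilde f_1$ has countable range. Its error is at most $C\epsilon_n+\gamma$.

To pass between the hybrid and $\mathcal G_n$, use $g=\tilde f_2$ and transform the data in $I_1$. The triangle inequality completes the proof. ∎

### A.3 A Lower Bound

The next lemma accumulates small differences over many binary subproblems, a strategy used by Brown and Zhang (1998) and Ray and Schmidt-Hieber (2018). We use a multiplicative utility so that the Bayes value factorizes exactly.

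**Lemma A.2.** *Let the outcomes be binary, and fix $c_0>0$. Suppose there are $N$ disjoint groups of units and numbers $u_i\in[0,\delta]$ such that, within each group,*
$$
\sum_i u_i^2=1,\qquad \sum_i u_i^3\ge c_0\delta .
$$
*Suppose that for each $\zeta\in\{0,1\}^N$, the class $\mathcal F$ contains a model in which unit $i$ of group $j$ has success probability $\sin^2\{\pi/6+(\zeta_j-\frac12)u_i\}$. The laws of the other units do not depend on $\zeta$. If $\delta$ is below a constant depending on $c_0$, and $r=\sqrt N\delta\le1$, then*
$$
\mathrm{LC}(\mathcal E_n,\mathcal G_n)\ge c\,r/\sqrt{\log(e/r)} .
$$

**Proof.** *Step 1: one group.* In either experiment, let $p_0,p_1$ be the two densities of the group's data, and let $\ell=\log(p_1/p_0)$. Let $H=\int\sqrt{p_0p_1}$, and write $\mathbb E_*$ for expectation under the density $\sqrt{p_0p_1}/H$.

Give $\zeta_j$ the uniform prior. For an action $a\in[0,1]$, let the loss be $e^xa^2$ if $\zeta_j=0$ and $(1-a)^2$ if $\zeta_j=1$. The constant $x$ is chosen below. The Bayes risk is
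$$
v=\frac12\int\frac{e^xp_0p_1}{e^xp_0+p_1}=\frac{e^{x/2}}4\,H\,\mathbb E_*\operatorname{sech}\Big(\frac{\ell-x}2\Big). \tag{A.13}
$$

In the Gaussian experiment (1), the squared distance between the two means is
$$
\sigma^2=16\sum_i\sin^2(u_i/2)=4+O(\delta^2).
$$
Thus $H=e^{-\sigma^2/8}=e^{-1/2}+O(\delta^2)$, and $\ell\sim N(0,\sigma^2)$ under $\mathbb E_*$.

In the real experiment, $H=\prod_i\cos u_i=e^{-1/2}+O(\delta^2)$. Under $\mathbb E_*$, the units are independent with success probabilities $1/4+O(u_i^2)$. Unit $i$ contributes $2\sqrt3\,u_i+O(u_i^3)$ to $\ell$ on success and $-2u_i/\sqrt3+O(u_i^3)$ on failure. So $\ell$ has variance $4+O(\delta^2)$ and third cumulant
$$
\kappa=\frac{16}{\sqrt3}\sum_iu_i^3+O(\delta^3)\asymp\delta .
$$
The identity $\mathbb E_*e^{\ell/2}=\mathbb E_*e^{-\ell/2}$, expanded in cumulants, shows that its mean is $-\kappa/24+O(\delta^3)$.

It follows that, for all real $t$,
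$$
\Big|\mathbb E_*e^{\mathrm it\ell}-e^{-2t^2}\Big[1+\frac\kappa6\Big\{(\mathrm it)^3-\frac{\mathrm it}4\Big\}\Big]\Big|\le C\delta^2(1+t^6).
$$
For $|t|\le\delta^{-1/3}$, this comes from the cumulant expansion, whose fourth-order remainder is $O(\delta^2t^4)$. For larger $|t|$, it holds because the left side is bounded.

Let $\Psi(x)=\mathbb E\operatorname{sech}\{(G-x)/2\}$ with $G\sim N(0,4)$. The Fourier transform of $\operatorname{sech}$ decays exponentially. Fourier inversion and (A.13) therefore give
$$
v^{\mathcal E}-v^{\mathcal G}=-\frac{e^{(x-1)/2}}{24}\,\kappa\,\Big\{\Psi'''(x)-\frac{\Psi'(x)}4\Big\}+O(\delta^2).
$$
If the term in braces vanished for all $x$, then $\Psi$ would be a linear combination of $1$, $e^{x/2}$ and $e^{-x/2}$. This is impossible, since $\Psi$ is positive and tends to zero at $\pm\infty$. Fix an $x$ at which the term is nonzero.

For small $\delta$, one and the same experiment then has Bayes risk smaller by at least $c\delta$ in every group. Call it the better experiment, and denote its Bayes risks by $v_j$.

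*Step 2: all groups.* Give $\zeta$ the uniform prior, and let $L_j$ be the loss in group $j$. Put $\bar L=\max(1,e^x)$. For $q\ge2$, let $t=1/(2\bar L\sqrt{Nq})$ and define the utility
$$
\mathcal U=\prod_{j=1}^N\frac{1-tL_j}{1-tv_j}.
$$
The factors are positive and the posterior is a product, so the groupwise Bayes rules maximize $\mathbb E\,\mathcal U$. In the worse experiment, every rule therefore has
$$
\mathbb E\,\mathcal U\le(1-ct\delta)^N\le1-c\,r/\sqrt q. \tag{A.14}
$$

In the better experiment, under the Bayes rule, $\mathcal U=\prod_j(1+tX_j)$, where the $X_j$ are independent, centered and bounded by $2\bar L$. Thus $\mathbb E\,\mathcal U=1$. Hoeffding's lemma gives
$$
\mathbb E\,\mathcal U^q\le\mathbb E\exp\Big(qt\sum_jX_j\Big)\le e^{q/2}.
$$
Consequently,
$$
\mathbb E\min(\mathcal U,e^2)\ge1-e^{-2(q-1)}\,\mathbb E\,\mathcal U^q\ge1-e^{2-q}.
$$

The truncated utility takes values in $[0,e^2]$. The worse experiment can therefore reproduce this value to within $e^2\,\mathrm{LC}(\mathcal E_n,\mathcal G_n)$. Comparison with (A.14) gives
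$$
e^2\,\mathrm{LC}(\mathcal E_n,\mathcal G_n)\ge c\,r/\sqrt q-e^{2-q}.
$$
Take $q=C\log(e/r)$ with $C$ large. ∎

### A.4 Proof of Theorem 2

**Part (a).** We may assume that $n$ is large. Let $1/h=\lceil(n/\log n)^{1/(2s+D)}\rceil$. Partition each cube of $\mathcal Z$ into cells of side $h$. Partition each cell into subcells $R$ of side $h/q_0$, where $q_0$ is a large fixed integer.

Since $s>D/2$, we have $(q_0/h)^d\le\sqrt n$, so Assumption 2(b) applies to the covariate subcells. Within each arm and covariate subcell, divide the units as evenly as possible between $I_1$ and $I_2$. For either set $I$, the measure $\mu_I=\sum_{i\in I}\mu_i$ satisfies $\mu_I(R)\ge cnh^D$. Write
$$
m_R(u)=\frac1{\mu_I(R)}\int_Ru\,d\mu_I .
$$

For functions $u$ of bounded $C^s$ norm, we claim that
$$
\|u\|_\infty\le C\Big\{\max_R|m_R(u)|+h^s\Big\}. \tag{A.15}
$$
On each cell, $u$ is within $Ch^s$ of a polynomial $P$ of degree less than $s$. By scaling and equivalence of norms on polynomials, the oscillation of $P$ on a subcell is at most $C/q_0$ times the supremum of $|P|$ on the cell. Choose $q_0$ so that this factor is at most $1/2$. On a subcell whose closure contains a maximizer of $|P|$, the average $|m_R(P)|$ is then at least half that supremum. This proves (A.15).

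The count of observations from $I_1$ in $R$, divided by $\mu_{I_1}(R)$, is unbiased for $m_R(f)$. The statistic $\sum_{i\in I_2}Z_i(1_R)/\{2\mu_{I_2}(R)\}$ is unbiased for $m_R(\sqrt f)$. Apply Bernstein's inequality in the first case and the Gaussian tail bound in the second. In each case, with probability at least $1-1/n$, all errors are at most
$$
C\sqrt{\log n/(nh^D)}\le C_1h^s .
$$

Enumerate a countable subset of $\mathcal F$ that is dense in the supremum norm. Let $\tilde f_j$ be its first element that matches the respective estimated averages to within $2C_1h^s$. If there is none, take the first element. Both $f$ and $\sqrt f$ have bounded $C^s$ norm. By (A.15), Assumption 1(b) holds with $\gamma=1/n$ and
$$
\delta=C(\log n/n)^{s/(2s+D)} .
$$

Piecewise polynomial approximation gives $\omega_{m-1}(\delta)\le\min(\delta,Cm^{-s/D})$. Since $s/D>1/2$, it follows that $\rho_n(\delta)\le C\delta^{1-D/(2s)}$. Hence
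$$
\rho_n(\delta)\le Cr_n\sqrt{\log n},\qquad \sqrt n\,\delta^2\le Cr_n\log n .
$$
Theorem 1 gives the result.

**Part (b).** Let $N$ be the largest $d$th power of an integer not exceeding $c_1\min\{n^{d/(2s+d)},\sqrt n\}$, where $c_1$ is small. Partition $\mathcal X$ into $N$ congruent cubes. Group $j$ consists of the units in arm 1 and cube $j$.

Fix a smooth function with values in $[0,1]$ that is supported inside the unit cube and equals one on $[1/3,2/3]^d$. Let $\chi_j$ be its rescaling to cube $j$. In group $j$, put $u_i=\alpha_j\chi_j(x_i)$, with $\alpha_j$ chosen so that $\sum_iu_i^2=1$.

Apply Assumption 2(b) to the cubes and to their central subcubes. This gives $\alpha_j\asymp\sqrt{N/n}$ and $\sum_iu_i^3\asymp\sqrt{N/n}$.

The function $\sum_j(\zeta_j-\frac12)\alpha_j\chi_j$ has $C^s$ norm at most $CN^{s/d}\sqrt{N/n}$, which is small when $c_1$ is small. Let the success probability in arm 1 be
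$$
\sin^2\Big\{\frac\pi6+\sum_j\Big(\zeta_j-\frac12\Big)\alpha_j\chi_j(x)\Big\},
$$
and let it be $1/4$ in the other arms. These models belong to $\mathcal F$.

Lemma A.2 applies with $r\asymp N/\sqrt n$, and $r\le1$ for small $c_1$. We have $r\asymp r_n$ when $s>d/2$, and $r\asymp1$ when $s\le d/2$. ∎

### A.5 Proof of Theorem 3

**Part (a).** Take $\mathcal Z=\{1,\dots,n\}\times\mathcal Y$, so that supremum norms refer to the design points. Put $t_i=T(x_i)$ and $\epsilon=\sqrt{p\log n/n}$. We may assume that $\sqrt p\,\epsilon$ is below a small constant, since otherwise the bound is trivial.

Fix an arm, one of the two sets of units, and a threshold $j$. Sums below run over the selected units. In the real experiment, let $U_i=1\{Y_i\le j\}$. In the Gaussian experiment, let $U_i=\sum_{j'\le j}(Z_{ij'}^2-1)/4$. In both cases the $U_i$ are independent and uniformly sub-exponential, with means $\Lambda(t_i^\top\beta)$.

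Consider the equation
$$
\sum_it_i\{U_i-\Lambda(t_i^\top\hat\beta)\}=0 .
$$
It has at most one root, because $\Lambda'>0$ and the Gram matrix is positive definite. Put
$$
H=\frac1n\sum_i\Lambda'(t_i^\top\beta)\,t_it_i^\top\succeq c\,\mathrm{Id},\qquad
S=\frac1n\sum_it_i\{U_i-\Lambda(t_i^\top\beta)\}.
$$
With $v=\hat\beta-\beta$, the equation becomes
$$
v=\Phi(v):=H^{-1}\Big\{S-\frac1n\sum_it_iR_i(v)\Big\},\qquad |R_i(v)|\le C(t_i^\top v)^2 .
$$

Define $\|v\|_*=\max\{\|v\|,\max_{l\le n}|t_l^\top v|\}$. Each $t_l^\top H^{-1}S$ is a weighted sum of the centered $U_i$. Both the sum of squared weights and the largest absolute weight are at most $Cp/n$. For a coordinate of $S$, these two quantities are at most $C/n$ and $C\sqrt p/n$. Bernstein's inequality and a union bound give $\|H^{-1}S\|_*\le C_1\epsilon$ with probability at least $1-n^{-2}$.

By the Gram matrix bounds and $\|t_l\|^2\le Lp$,
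$$
\Big\|H^{-1}\frac1n\sum_it_iR_i(v)\Big\|_*\le C\sqrt p\,\Big(\frac1n\sum_iR_i(v)^2\Big)^{1/2}\le C\sqrt p\,\|v\|_*^2 .
$$
Since $\sqrt p\,\epsilon$ is small, $\Phi$ maps the ball $\{\|v\|_*\le2C_1\epsilon\}$ into itself. Brouwer's theorem gives a root in this ball.

Repeat this for every arm and threshold. Then choose an element of a countable dense subset of $\mathcal F$ within $C\epsilon$ of the fitted model, using a fixed default if a root or such an element does not exist. Assumption 1(b) holds with $\delta=C\epsilon$ and $\gamma\le C/n^2$.

If $\|f-g\|_\infty\le\delta$, their linear indices differ by at most $C\delta$, because $\Lambda^{-1}$ is Lipschitz on $[1/L,1-1/L]$. A Taylor expansion at $g$ places $f-g$ within $C\delta^2$ of a linear space of dimension at most $KJp$. Thus
$$
\rho_n(\delta)\le C(\sqrt p\,\delta+\sqrt n\,\delta^2)\le Cp\log n/\sqrt n .
$$
Theorem 1 gives the result.

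**Part (b).** Each stratum has $n'=n/(Kp)$ units in arm 1, and its success probability may be chosen freely near $1/4$. Apply Lemma A.2 to $N=\min(p,n')$ of these groups, with $u_i=\delta=n'^{-1/2}$. Then $\sqrt N\delta=\min\{1,p\sqrt{K/n}\}$, which proves the claim. ∎

### A.6 Proof of Proposition 1

Give the units distinct covariate values, and let $\mathsf H$ be an $n\times n$ Hadamard matrix. The parameter is $(l,\sigma)\in\{1,\dots,n\}\times\{\pm1\}$, with the uniform prior. Unit $i$ has success probability
$$
\sin^2\Big\{\frac\pi4+\frac{\sigma\epsilon\,\mathsf H_{li}}{2\sqrt n}\Big\},
$$
where $\epsilon>0$ is small and fixed. Let $\psi$ be truncation to $[-2,2]$. An action $a\in\{\pm1\}^n$ has utility $\sigma\,\psi\{(\mathsf Ha)_l/\sqrt n\}$.

In the real experiment, take $a_i=2Y_i-1$. By the central limit theorem, the expected utility tends to
$$
\mathbb E\,\psi(\epsilon+G_0)=\epsilon\Pr(|G_0|\le2)+O(\epsilon^3),\qquad G_0\sim N(0,1).
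$$

By sufficiency, the Gaussian experiment reduces to observing $z_i=\sigma\epsilon_n\mathsf H_{li}/\sqrt n+\varepsilon_i$, where $\epsilon_n=2\sqrt n\sin\{\epsilon/(2\sqrt n)\}\to\epsilon$. Under pure noise, $G=\mathsf Hz/\sqrt n$ is a standard normal vector. The likelihood ratio against pure noise is $\exp(\sigma\epsilon_nG_l-\epsilon_n^2/2)$. The best expected utility is therefore
$$
\mathbb E\max_a\frac1n\sum_le^{-\epsilon_n^2/2}\sinh(\epsilon_nG_l)\,\psi\Big\{\frac{(\mathsf Ha)_l}{\sqrt n}\Big\}
\le\frac{\epsilon_n}n\,\mathbb E\max_a\sum_lG_l\,\psi\Big\{\frac{(\mathsf Ha)_l}{\sqrt n}\Big\}+C\epsilon^3 .
$$
Since $\psi$ is 1-Lipschitz, the Sudakov–Fernique inequality bounds the last expectation by
$$
\mathbb E\max_aG^\top\mathsf Ha/\sqrt n=n\sqrt{2/\pi}.
$$
Finally, $\Pr(|G_0|\le2)>0.95>\sqrt{2/\pi}$. For small $\epsilon$, the optimal values of this bounded utility therefore stay apart as $n\to\infty$. ∎

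### A.7 Proof of Corollary 1

For each stage design satisfying Assumption 2(b), Theorem 2(a) gives kernels in both directions. In both experiments, the law of the observations is continuous in the design in total variation, uniformly over $\mathcal F$. We may therefore use the kernels attached to a countable dense set of such designs. This makes the choice measurable at an arbitrarily small cost.

After each stage, convert the available observations by this kernel and pass them to the given procedure. Use an arbitrary kernel if Assumption 2(b) fails. Couple the simulated run with the original run one stage at a time. If the histories agree and the design at stage $b$ satisfies Assumption 2(b), the next observations differ with probability at most $Cr_{n_b}(\log n_b)^2$. The original run meets a design violating Assumption 2(b) with probability at most $\gamma$. Summing these probabilities proves the claim. ∎
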